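\documentclass[a4paper,11pt,oneside,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=\textup{(\arabic*)},itemsep=0.4em,leftmargin=0.9cm}

\newcommand{\defit}[1]{\textsf{#1}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ad}{\mathbb A}
\newcommand{\Pu}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
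\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\df}[1]{\CC\langle #1\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Rigid series with multiplicative coefficients]{Rigid differentially algebraic series with multiplicative coefficient sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11N64, 12H05; Secondary 11F11, 11F37, 34M15}
\keywords{Multiplicative sequences, differentially algebraic series, modular forms, converse theorems, modular equations}

\begin{document}

\begin{abstract}
We classify the power series $F$ with multiplicative coefficients that are rigid solutions of an algebraic differential equation, of any order and any degree.
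Rigidity means that every Puiseux series solving the linearized equation is a multiple of $xF'(x)$.
Such a series is rational or comes, by differentiation, from a holomorphic modular form of integral or half-integral weight on a congruence subgroup, with $E_2$ admitted in weight two.
All of these cases occur.
This is a nonlinear counterpart of the theorems of B\'ezivin, Bell--Bruin--Coons, and Bell--Smertnig.
It is also a converse theorem for modular forms in which no growth condition, no shape of the Euler factors, and no functional equation of an $L$-function is assumed.
\end{abstract}

\maketitle

\section{Introduction}

We call $f\colon \N\to\CC$ \defit{multiplicative} if $f(1)=1$ and $f(mn)=f(m)f(n)$ for all coprime $m$ and $n$.
The values of such a sequence at prime powers can be chosen freely.
Very little of this freedom survives if the generating series $F=\sum_{n\ge1}f(n)x^n$ has to satisfy a functional equation.

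For linear differential equations this is made precise by the following result.
It is due to B\'ezivin \cite{Bez95} and to Bell, Bruin, and Coons, after S\'ark\"ozy \cite{Sar78} had treated rational series.

\begin{theorem}[{\cite[Theorems 1.5 and 1.6]{BBC12}}]\label{t:bbc}
Let $f$ be multiplicative and not eventually zero.
If $F$ is $D$-finite, then $f(n)=n^r\chi(n)$ with $r\in\Z$ and $\chi$ periodic.
If $F$ is algebraic over $\CC(x)$, then $F$ is rational.
\end{theorem}

Linear Mahler equations were recently treated by Bell and Smertnig, who built on the classification of multiplicative automatic sequences by Konieczny, Lema\'nczyk, and M\"ullner \cite{KLM22}.

\begin{theorem}[{\cite[Theorem 1.3]{BS26}}]\label{t:bs}
If $f$ is multiplicative and $F$ is a Mahler series, then there are a prime $p$, a linear recurrence sequence $g$, an integer $r\ge0$, and an eventually periodic $\chi$ such that $f(p^im)=g(i)m^r\chi(m)$ whenever $p\nmid m$.
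\end{theorem}

Thus linear equations produce little more than Dirichlet characters.
They miss Ramanujan's $\tau$-function, the sum of divisors, and the coefficients of $L$-functions of elliptic curves.
The generating series of these sequences satisfy \emph{nonlinear} differential equations, as do all modular forms \cite[Section 5]{Zag08}.
The question is whether modular forms are the only new examples that nonlinear equations admit.
We show that they are, under a non-degeneracy condition.

Write $\theta=x\,\frac{d}{dx}$.
Suppose that $F$ satisfies an algebraic differential equation
\begin{equation}\label{eq:ade}
P(x,F,\theta F,\dots,\theta^dF)=0,\qquad P\in\CC[x,Y_0,\dots,Y_d].
\end{equation}
The \defit{linearization} of \eqref{eq:ade} at $F$ is the operator
\[
L=\sum_{i=0}^d\frac{\partial P}{\partial Y_i}(x,F,\theta F,\dots,\theta^dF)\,\theta^i .
\]
Its kernel describes the first-order deformations of the solution $F$.
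If $P$ does not involve $x$, then every $F(cx)$ is again a solution, and hence $L(\theta F)=0$.

\begin{definition}\label{d:rigid}
The series $F$ is a \defit{rigid solution} of \eqref{eq:ade} if every formal Puiseux series $y$ with $Ly=0$ is a constant multiple of $\theta F$.
It is \defit{rigid} if it is a rigid solution of at least one algebraic differential equation.
\end{definition}

This is a non-resonance condition.
The order of a nonzero Puiseux series in the kernel of $L$ is a rational root of the indicial polynomial of $L$.
So $F$ is rigid if this polynomial has no rational root.
It is also rigid if $P$ does not involve $x$ and the only rational root is $1$, with any multiplicity.
The order $d$ is unrestricted, and $L$ may have an irregular singularity.

Let $E_2=1-24\sum_{n\ge1}\sigma_1(n)x^n$, where $\sigma_1(n)$ is the sum of the divisors of $n$.
Our main result is the following.

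\begin{theorem}\label{t:main}
Let $f\colon\N\to\CC$ be multiplicative.
The formal series $F=\sum_{n\ge1}f(n)x^n$ is rigid if and only if one of the following holds.
\begin{enumerate}
\item\label{main:rat} The series $F$ is rational.
\item\label{main:mod} There is an integer $r\ge0$ such that $f(n)=n^ra(n)$ for all $n\ge1$, where
\[
\sum_{n\ge0}a(n)x^n=H+cE_2,\qquad x=\exp(2\pi\ii\tau).
\]
Here $H$ is a holomorphic modular form of weight $k\in\frac12\Z$ on a congruence subgroup of $\SL_2(\Z)$, and the constant $c$ is zero unless $k=2$.
\end{enumerate}
\end{theorem}

The sequence $f$ is not assumed to take algebraic values, and $F$ is not assumed to converge.
No group appears in the hypothesis.
Hecke theory turns the conclusion into an explicit list.

\begin{corollary}\label{c:list}
If $f$ is multiplicative and $F$ is rigid, then, up to finitely many Euler factors, the Dirichlet series $\sum f(n)n^{-s}$ is one of the following:
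\begin{enumerate}
\item $1$ or $L(s-r,\chi)$;
\item $L(2s-r,\chi)$ with $\chi(-1)=(-1)^r$;
\item $L(s-r,\chi)L(s-r-k+1,\psi)$ with $k\in\N$ and $\chi\psi(-1)=(-1)^k$;
\item $L(s-r,g)$ with $g$ a holomorphic cuspidal newform of integral weight.
\end{enumerate}
Here $r\ge0$ is an integer, and $\chi$ and $\psi$ are Dirichlet characters.
\end{corollary}

For example, the generating series of $n\mapsto\sum_{m\mid n}m^l$, with $l\ge0$, is rigid exactly when $l$ is odd.
Those of the Liouville function, the M\"obius function, and the totient function are not rigid.

Automorphic forms on arbitrary Fuchsian groups of finite covolume are rigid.
This gives the next corollary, which applies in particular to non-arithmetic groups, to noncongruence subgroups, and to forms with poles.

\begin{corollary}\label{c:fuchsian}
Let $\Gamma\subseteq\PSL_2(\R)$ be a discrete subgroup of finite covolume containing $\tau\mapsto\tau+1$.
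Let $\sum_{n\ge0}f(n)x^n$ be the expansion at $\infty$ of an automorphic form for $\Gamma$ that is meromorphic on the upper half-plane and at the cusps, has rational weight, and has a multiplier system of finite order.
If $f$ is multiplicative on $\N$, then it is as in \ref{main:mod} of Theorem~\ref{t:main}.
\end{corollary}

We have not been able to remove the rigidity hypothesis.
Not every differentially algebraic series with multiplicative coefficients is rigid, as the polylogarithms show.
We expect that $\theta^mF$ is always rigid for some $m\ge0$.
By Theorem~\ref{t:main} this would mean that the same list, with $r\in\Z$, is complete in general.
In particular, we do not prove that the generating series of the Liouville function is differentially transcendental.

The converse theorems of Hecke and Weil characterize modular forms by functional equations of Dirichlet series.
Their variants with an Euler product, such as \cite{CF95,BLZ26}, still assume one functional equation.
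Closer to our question are the work of Larsen \cite{Lar21} on multiplicative series with multiplicative powers, and that of Golyshev and Vlasenko \cite{GV15}, who determined which members of an explicit family of linear equations of order three lead to multiplicative expansions.

The proof starts from linear relations between the series $F(\zeta x^m)$, with $\zeta$ a root of unity.
These relations express multiplicativity, and they also underlie \cite{BS26}.
In Section~\ref{s:deform} we apply them to the deformations of $F$, which we study through K\"ahler differentials in the manner of Ax \cite{Ax71}.
The deformations give derivations $\partial_0,\partial_1,\dots$, and the key observation is that $\partial_j$ must send $F$ to a multiple of $\sum n^{1-j}f(n)x^n$, up to a constant.
In Section~\ref{s:lie} we deduce that the $\partial_j$ span a subalgebra of $\mathfrak{sl}_2$.
This reduces an equation of arbitrary order to a Schwarzian equation for a function $t$ that also satisfies a modular equation.

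In Section~\ref{s:schwarz} we show that such a function is algebraic or modular.
The statement is related to the theorem of Cummins and Gannon on modular equations \cite{CG97}.
As in the work of Casale, Freitag, and Nagloo \cite{CFN20}, arithmeticity comes from a theorem of Margulis.
In Section~\ref{s:cong} we exclude noncongruence forms and weights outside $\frac12\Z$.
The use of the congruence subgroup property of $\SL_2(\Z[1/\ell])$ for such purposes goes back to Serre's letter in \cite{Tho89}; see also \cite{CDT25}.
Section~\ref{s:end} assembles the proof.
Theorem~\ref{t:bbc} is used there, so we do not reprove it.

\smallskip
\noindent\textbf{Notation.}
Let $\Pu=\bigcup_{m\ge1}\CC(\!(x^{1/m})\!)$ be the algebraically closed field of formal Puiseux series.
A \defit{differential field} is a subfield $K\subseteq\Pu$ that contains $\CC$ and is stable under $\theta$.
We write $\overline K$ for its algebraic closure in $\Pu$, and $\df u$ for the differential field generated by $u$.
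All derivations are $\CC$-linear.
Convergent series are also regarded as functions of $\tau$ in the upper half-plane $\HH$, through $x=\exp(2\pi\ii\tau)$.
The modular invariant is denoted by $J$, the discriminant by $\Delta$, and $\vartheta=\sum_{n\in\Z}x^{n^2}$.
Half-integral weight is meant in the sense of Shimura \cite{Shi73}, that is, with the automorphy factor of $\vartheta$.

\section{Preliminaries}\label{s:prelim}

We fix notation for substitutions, recall the formal theory of linear differential equations, and restate rigidity as a property of differential fields.

\subsection{Substitutions}

Let $z$ be an indeterminate that stands for $\log x$.
Extend $\theta$ to $\Pu[z]$ by $\theta z=1$, and let $\nu=\partial/\partial z$.
For $a\in\Q_{>0}$ and $b\in\Q$, define automorphisms of $\Pu[z]$ by
\[
\sigma_a\colon\ x^s\mapsto x^{as},\ z\mapsto az,
\qquad
T_b\colon\ x^s\mapsto \exp(2\pi\ii bs)x^s,\ z\mapsto z+2\pi\ii b .
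\]
They correspond to $\tau\mapsto a\tau$ and $\tau\mapsto\tau+b$.
Let $B$ be the group that they generate.
The operators $\theta$, $\nu$, and $T_b$ commute with each other, and
\begin{equation}\label{eq:comm}
\theta\sigma_a=a\sigma_a\theta,\qquad \nu\sigma_a=a\sigma_a\nu,\qquad \sigma_aT_b\sigma_a^{-1}=T_{b/a}.
\end{equation}

On Laurent series, the operator $\Pi_m=\frac1m\sum_{j=0}^{m-1}T_{j/m}$ keeps the terms whose exponent is divisible by $m$.
If $G=\sum_{n\ge1}a(n)x^n$ has multiplicative coefficients, then
\begin{equation}\label{eq:hecke}
(\Pi_{p^i}-\Pi_{p^{i+1}})G=a(p^i)\,\sigma_{p^i}(1-\Pi_p)G
\qquad\text{for all primes $p$ and all $i\ge0$.}
\end{equation}
For a prime $\ell$, let $\cB_\ell$ be the set consisting of the maps
\[
\tau\mapsto\tau+j/\ell^2\quad(0<j<\ell^2)
\qquad\text{and}\qquad
\tau\mapsto\ell\tau+j/\ell\quad(0\le j<\ell).
\]
Take $p=\ell$ and $i=1$ in \eqref{eq:hecke}.
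The coefficient of $G$ itself is $\ell^{-1}-\ell^{-2}\ne0$, so
\begin{equation}\label{eq:solve}
G(\tau)=\sum_{\beta\in\cB_\ell}c_\beta\,G(\beta\tau)
\end{equation}
with constants $c_\beta$.
These constants sum to $1$ over the maps of the first kind, and to $0$ over those of the second kind.

\subsection{Differential modules}

Let $M$ be a differential module over $(\Pu,\theta)$ that is a union of finite-dimensional submodules.
For $c\in\Pu$ without terms of positive exponent, let $M_c$ be the $\Pu$-span of the vectors that are killed by a power of $\theta-c$.
It depends only on $c$ modulo $\Q$.
By the Hukuhara--Turrittin--Levelt theorem \cite[Chapter 3]{PS03},
\begin{equation}\label{eq:htl}
M=\bigoplus_{c\bmod\Q}M_c
\qquad\text{and}\qquad
M_0=\Pu\otimes_\CC U,
\end{equation}
where $U$ is the $\CC$-vector space of vectors that are killed by a power of $\theta$.

Let $\Omega_{\Pu/\CC}$ be the space of K\"ahler differentials of the abstract field $\Pu$.
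The group $B$ acts on it, and so does $\theta$, by $\theta(g\,\dd u)=\theta g\,\dd u+g\,\dd\theta u$.
For a differential field $K$, let $M(K)$ be the $\Pu$-span of all $\dd u$ with $u\in K$.
We use three standard facts.
The dimension of $M(K)$ is the transcendence degree of $K$ over $\CC$.
An element $v\in\Pu$ lies in $\overline K$ if and only if $\dd v\in M(K)$.
Derivations from $K$ to a $\Pu$-vector space correspond to $\Pu$-linear maps on $M(K)$.

All differential fields below consist of differentially algebraic elements, so that \eqref{eq:htl} applies to $M(K)$.
We write $U(K)$ for the corresponding space $U$.
Let $W(K)$ be the $\CC$-vector space of derivations $K\to\Pu[z]$ that commute with $\theta$.
The operator $\nu$ acts on $W(K)$ by composition.
Its kernel consists of those elements of $W(K)$ that take values in $\Pu$.

\begin{lemma}\label{l:dual}
Restricting to $U(K)$ and setting $z=0$ gives an isomorphism $W(K)\to U(K)^*$.
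It identifies $\nu$ with the transpose of $\theta$.
\end{lemma}

\begin{proof}
An element $D\in W(K)$ is a morphism of differential modules $M(K)\to\Pu[z]$.
Since $\Pu[z]=\Pu\otimes\CC[z]$, it kills $M(K)_c$ for $c\notin\Q$ and maps $U(K)$ to $\CC[z]$.
On $\CC[z]$ we have $\theta=\nu$.
The maps $U(K)\to\CC[z]$ that commute with $\theta$ are therefore exactly the maps $w\mapsto\sum_i\phi(\theta^iw)z^i/i!$ with $\phi\in U(K)^*$.
\end{proof}

\subsection{Rigid fields}

\begin{definition}
A differential field $K\ne\CC$ is \defit{rigid} if it has finite transcendence degree and the kernel of $\nu$ on $W(K)$ is $\CC\theta$.
\end{definition}

By Lemma~\ref{l:dual}, the second condition says that the nilpotent operator $\nu$ has a single Jordan block.

\begin{lemma}\label{l:rigid}
\begin{enumerate}
\item\label{rigid:sub} If $K$ is rigid, then so is every differential field $K'\ne\CC$ contained in $\overline K$.
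\item\label{rigid:eq} A nonconstant power series $F$ is rigid if and only if $\df F$ is rigid.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{rigid:sub}
We have $U(K')\subseteq U(K)$, so $W(K')$ is a quotient of $W(K)$.
A nonzero quotient of a Jordan block is a Jordan block.

\ref{rigid:eq}
Let $K=\df F$, and suppose that $F$ is a rigid solution of \eqref{eq:ade}.
Then $P\ne0$, so $K$ has finite transcendence degree.
Let $D\colon K\to\Pu$ be a derivation commuting with $\theta$.
Extend it to $K(x)$, setting $Dx=0$ if $x$ is transcendental over $K$.
The extension commutes with $\theta$, and hence $Dx=cx$ with $c\in\CC$.
Applying $D-c\theta$ to \eqref{eq:ade} gives $L(DF-c\theta F)=0$.
Thus $DF\in\CC\theta F$, and $D\in\CC\theta$.

Conversely, let $K$ be rigid of transcendence degree $d$.
Let $P\in\CC[Y_0,\dots,Y_d]$ be the irreducible relation between $F,\dots,\theta^dF$.
Its linearization $L$ has order $d$ and kills $\dd F$, so
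\begin{equation}\label{eq:cyclic}
M(K)\cong\Pu[\theta]/\Pu[\theta]L .
\end{equation}
Hence every $y\in\Pu$ with $Ly=0$ equals $DF$ for a derivation $D\colon K\to\Pu$ commuting with $\theta$.
\end{proof}

For nonconstant $t\in\Pu$, consider the normalized Schwarzian derivative
\[
\cS(t)=\frac{\theta^3t}{(\theta t)^3}-\frac32\,\frac{(\theta^2t)^2}{(\theta t)^4}.
\]

\begin{lemma}\label{l:schwarz-rigid}
If $\cS(t)$ is algebraic over $\CC(t)$, then $\df t$ is rigid.
\end{lemma}

\begin{proof}
The transcendence degree is at most $3$.
Let $D\colon\df t\to\Pu$ be a derivation commuting with $\theta$, and write $Dt=w\,\theta t$.
The derivation $D-w\theta$ kills $t$, and therefore $\cS(t)$.
A direct computation gives $(D-w\theta)\cS(t)=\theta^3w/(\theta t)^2$.
So $\theta^3w=0$, and $w$ is constant.
\end{proof}

\section{Deformations of multiplicative series}\label{s:deform}

In this section and the next, $f$ is multiplicative and not eventually zero, and $F$ is rigid.
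In particular, there are infinitely many prime powers $q$ with $f(q)\ne0$.
For $m\in\Z$, put
\[
F_m=\sum_{n\ge1}n^mf(n)x^n .
\]
We show that the deformations of $F$ extend to many of the series $F(\zeta x^a)$ at once, and we compute them.

\subsection{A group of substitutions}

Call a finite set $I\subseteq B$ a \defit{circuit} if the family $(\gamma F)_{\gamma\in I}$ is linearly dependent over $\CC$ and no proper subfamily is.
Left translates of circuits are circuits.
Let $B'\subseteq B$ be the subgroup generated by all $\gamma^{-1}\gamma'$ with $\gamma$ and $\gamma'$ in a common circuit.
Each circuit lies in one left coset of $B'$, and each linear relation between the $\gamma F$ is a sum of relations supported on circuits.
Hence the part of a relation that is supported on a given left coset of $B'$ is again a relation.

\begin{lemma}\label{l:group}
The group $B'$ contains $T_{1/p}$ for every prime $p$.
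If $q>1$ is a power of $p$ with $f(q)\ne0$, then $B'$ contains $\sigma_q$ and all $T_b$ with $b\in\Z[1/p]$.
\end{lemma}

\begin{proof}
Since $T_1F=F$, we have $T_1\in B'$.
Let $q=p^i>1$ with $f(q)\ne0$.
Then the two sides of \eqref{eq:hecke} for $F$ are nonzero.
So some coset of $B'$ contains both an element $T_b$ from the left side and an element $\sigma_qT_{b'}$ from the right side.
Thus $\sigma_qT_{b''}\in B'$ for some $b''\in\Z[1/p]$.
Conjugating $T_1$ by the powers of this element gives all $T_{1/q^n}$.
It follows that also $\sigma_q\in B'$.

If $f(p^i)=0$ for all $i\ge1$, then $\Pi_pF=0$.
Two of the elements $T_{j/p}$ with $0\le j<p$ must then lie in the same coset.
As $p$ is prime, this implies $T_{1/p}\in B'$.
\end{proof}

Let $\cK$ be the algebraic closure of the differential field generated by all $\gamma F$ with $\gamma\in B'$.
It is stable under $B'$.
At this point we do not know that its transcendence degree is finite.

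\begin{proposition}\label{p:derivations}
The space $W(\cK)$ has finite dimension $e\ge1$, and the kernel of $\nu$ on it is $\CC\theta$.
There are derivations $\partial_0=\theta,\partial_1,\dots,\partial_{e-1}\colon\cK\to\Pu$ that restrict to a basis of $U(\cK)^*$ and satisfy
\begin{equation}\label{eq:partial}
\partial_j\theta-\theta\partial_j=\partial_{j-1},\qquad
\partial_jT_b=T_b\partial_j,\qquad
\partial_j\sigma_a=a^{1-j}\sigma_a\partial_j
\end{equation}
for all $T_b\in B'$ and $\sigma_a\in B'$.
Here $\partial_{-1}=0$.
\end{proposition}

\begin{proof}
Write $W=W(\cK)$, and let $D\in W$ with $\nu D=0$.
Each field $\df{\gamma F}=\gamma\df F$ is rigid.
So $D(\gamma F)=c(\gamma)\,\theta\gamma F$ for $\gamma\in B'$, with constants $c(\gamma)$.
Let $\sum_{\gamma\in I}\lambda_\gamma\,\gamma F=0$ be the relation on a circuit $I\subseteq B'$.
Applying $D$, and using that no $\gamma F$ has a constant term, we get $\sum\lambda_\gamma c(\gamma)\,\gamma F=0$.
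By minimality, $c$ is constant on $I$.
By the definition of $B'$, it is then constant on $B'$, and $D\in\CC\theta$.

If $d$ is the transcendence degree of $\df F$, then $\nu^d$ kills each $W(\df{\gamma F})$, and hence $W$.
So $W$ is a single Jordan block of some size $e\le d$.

The group $B'$ acts on $W$ by $D\mapsto\gamma^{-1}D\gamma$.
By \eqref{eq:comm}, an element $\sigma_a\in B'$ acts on $\ker\nu^{j+1}/\ker\nu^j$ as the scalar $a^{1-j}$.
These scalars are distinct if $a\ne1$, and the $\sigma_a$ commute with each other.
Hence $W$ has a basis $D_0=\theta,D_1,\dots,D_{e-1}$ with
\[
\nu D_j=D_{j-1}\qquad\text{and}\qquad\sigma_a^{-1}D_j\sigma_a=a^{1-j}D_j .
\]

An element $T_b\in B'$ commutes with $\nu$ and fixes $\theta$, so it acts unipotently on $W$.
Let $m$ be an integer that is divisible by the denominators of all exponents of $x$ in the $D_jF$.
Then
\[
(T_m^{-1}DT_m)F=\exp(-2\pi\ii m\nu)DF\qquad\text{for all }D\in W.
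\]
The map $D\mapsto DF$ is injective, because its kernel is stable under $\nu$ and does not contain $\theta$.
So $T_m$ acts on $W$ as $\exp(-2\pi\ii m\nu)$.
Unipotent roots of unipotent operators are unique, and therefore $T_b$ acts as $\exp(-2\pi\ii b\nu)$.
Write $D=\sum_iz^iD^{(i)}$ with derivations $D^{(i)}\colon\cK\to\Pu$.
We have shown that
\[
\sum_i(z-2\pi\ii b)^i\,T_b^{-1}D^{(i)}T_b=\sum_i(z-2\pi\ii b)^iD^{(i)},
\]
so each $D^{(i)}$ commutes with $T_b$.

Now put $\partial_j=D_j^{(0)}$.
Then $D_j=\sum_{i\le j}z^i\partial_{j-i}/i!$.
Setting $z=0$ in $D_j\theta=\theta D_j$ gives the first identity in \eqref{eq:partial}.
The other two follow from the above, and the assertion about $U(\cK)^*$ is Lemma~\ref{l:dual}.
\end{proof}

\subsection{The action of the derivations}

The next lemma is the central use of multiplicativity.

\begin{lemma}\label{l:twist}
If $m\in\Z$ and $F_m\in\cK$, then $\partial_jF_m\in\CC F_{m+1-j}+\CC$ for all $j$.
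\end{lemma}

\begin{proof}
The series $\partial_jF_m$ is fixed by $T_1$, so it is a Laurent series $\sum_{n\in\Z}g(n)x^n$.
Let $p$ be a prime.
If $f$ is nonzero at some power $q>1$ of $p$, apply $\partial_j$ to the relations \eqref{eq:hecke} for $F_m$.
Otherwise apply it to $\Pi_pF_m=0$.
By Lemma~\ref{l:group}, all substitutions that occur with a nonzero coefficient lie in $B'$.
In both cases \eqref{eq:partial} gives
\[
g(p^in)=p^{i(m+1-j)}f(p^i)\,g(n)\qquad\text{for all $i\ge0$ and $n\in\Z$ with $p\nmid n$.}
\]
Hence $g(\pm n)=n^{m+1-j}f(n)g(\pm1)$ for all $n\in\N$.
A Laurent series has only finitely many terms of negative exponent, and $f$ is not eventually zero.
So $g(-1)=0$.
\end{proof}

\subsection{The unipotent subfield}

Write $M_0=M(\cK)_0$.
By Proposition~\ref{p:derivations} it has dimension $e$, and the $\partial_j$ form a basis of its dual.
Define
\[
\cL=\{\,v\in\cK:\dd v\in M_0\,\}.
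\]
This is an algebraically closed differential field, and it is stable under $B'$.

\begin{lemma}\label{l:unipotent}
\begin{enumerate}
\item\label{uni:u} There is a power $q>1$ of a prime $p$ such that $f(q)\ne0$ and $u=(1-\Pi_p)F$ lies in $\cL$.
\item\label{uni:min} If $v\in\cL$ is nonconstant, then $M(\df v)=M_0$ and $\cL=\overline{\df v}$. In particular, $\cL$ has transcendence degree $e$.
\item\label{uni:Q} There is a monic $Q\in\CC[X]$ with $Q(0)\ne0$ such that, for $Q_1\in\CC[X]$, we have $Q_1(\theta)F\in\cL$ if and only if $Q$ divides $Q_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{uni:u}
Assign a \defit{type} to each summand $M(\cK)_c$ with $c\notin\Q$.
If $c$ is nonconstant, the type is the order of $c$, a negative rational number.
If $c$ is constant, the type is its class in the $\Q$-vector space $\CC/\Q$.
The substitutions $T_b$ preserve types.
The substitution $\sigma_a$ replaces $c$ by $a\sigma_a(c)$, so it multiplies types by $a$.

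Let $I$ be the finite set of types that occur in $\dd F$.
For all but finitely many $a$ we have $aI\cap I=\emptyset$.
Choose $q=p^i>1$ with $f(q)\ne0$ and $qI\cap I=\emptyset$, and take differentials in \eqref{eq:hecke}.
The types on the left lie in $I$, and those on the right lie in $qI$.
Hence $\sigma_q\dd u\in M_0$, and $u\in\cL$.

\ref{uni:min}
The annihilator of $U(\df v)$ in $W(\cK)=U(\cK)^*$ is stable under $\nu$.
It does not contain $\theta$, since $\dd v$ lies in the $\Pu$-span of $U(\df v)$ and $\theta v\ne0$.
So it is zero, and $M(\df v)=M_0$.
The other claims follow.

\ref{uni:Q}
Let $\omega$ be the sum of the components of $\dd F$ outside $M_0$.
The operators in $\Pu[\theta]$ that kill $\omega$ form a nonzero left ideal.
Let $Q$ be its monic generator.
Summing the relations \eqref{eq:hecke} shows that $F-\Pi_{p^n}F\in\cL$ for all $n$.
Thus $\omega=\Pi_{p^n}\omega$.
Since $T_1\omega=\omega$, it follows that $\omega$ is fixed by every $T_{1/p^n}$.
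The coefficients of $Q$ are then fixed as well, so they are constants.
Clearly $Q_1(\theta)F\in\cL$ if and only if $Q_1(\theta)\omega=0$.
Finally, if $Q=XQ_2$, then $Q_2(\theta)\omega$ is a nonzero vector killed by $\theta$.
It would lie in $M_0$, which is impossible.
\end{proof}

We fix $p$, $q$, $u$, and $Q$ as in this lemma.

\section{The Lie algebra of deformations}\label{s:lie}

Here we pass from an equation of arbitrary order to a Schwarzian equation.
The outcome is the following statement.

\begin{proposition}\label{p:t}
There is a nonconstant $t\in\cL$, meromorphic on the open unit disc, such that $\partial_jt=0$ for $1\le j<e$, and such that $t(x^q)$ and $\cS(t)$ are algebraic over $\CC(t)$.
\end{proposition}

We begin with convergence.
A theorem of Malgrange \cite{Mal89}, see also \cite[Theorem 1]{GG13}, says that a formal power series solution of \eqref{eq:ade} converges if the linearization has order exactly $d$ and is regular singular at $0$.

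\begin{lemma}\label{l:conv}
Every element of $\cL$ is a convergent Puiseux series.
Every power series in $\cL$ with multiplicative coefficients converges on the open unit disc.
\end{lemma}

\begin{proof}
The module $M(\df u)=M_0$ is regular singular.
By \eqref{eq:cyclic}, so is the linearization of the minimal equation of $u$, and hence $u$ converges.
The convergent Puiseux series form an algebraically closed differential field, which therefore contains $\cL$.

Let $G\in\cL$ have multiplicative coefficients and radius of convergence $R_0<1$.
Choose $R_0<R<1$, and then $m$ such that $\sigma_q^mu$ converges for $|x|<R$.
By \ref{uni:min} of Lemma~\ref{l:unipotent}, the series $G$ is algebraic over $\df{\sigma_q^mu}$, and this field consists of functions meromorphic for $|x|<R$.
So the set of singular points of $G$ on the circle $|x|=R_0$ is finite.
Let $x_0$ be one of them.
If the prime $\ell$ is large, then $\zeta x_0$ is not singular for any $\ell^2$-th root of unity $\zeta\ne1$.
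Also $|x_0^\ell|<R_0$.
Every term on the right of \eqref{eq:solve} is therefore regular at $x_0$, a contradiction.
\end{proof}

When they exist, we write $h=\partial_1$ and $\delta=\partial_2$.

\begin{lemma}\label{l:sl2}
Each $\partial_j$ maps $\cL$ into itself, and $e\le3$.
If $e\ge2$, then $[h,\partial_j]=(1-j)\partial_j$ on $\cL$, and $F\in\cL$.
\end{lemma}

\begin{proof}
We have $\theta^mu=(1-\Pi_p)F_m$.
So Lemma~\ref{l:twist} gives $\partial_j\theta^mu\in\CC\,\theta^{m+1-j}u$ for $m\ge e$.
Thus $\partial_j$ maps $\df{\theta^eu}$ into $\cL$, and it does the same with the algebraic closure of this field, which is $\cL$.

Let $\mathfrak g$ be the set of derivations of $\cL$ into itself that are killed by a power of $\ad\theta$.
It is a Lie algebra, and it contains the $\partial_j$ by \eqref{eq:partial}.
Derivations of $\cL$ are elements of $M_0^*=\Pu\otimes U(\cK)^*$, and $\ad\theta$ acts on them as the dual connection.
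The vectors killed by a power of this connection form $U(\cK)^*$.
So $\partial_0,\dots,\partial_{e-1}$ is a basis of $\mathfrak g$.

Suppose that $e\ge2$.
Conjugation by $\sigma_q$ fixes $h$ and has the $\partial_j$ as eigenvectors with distinct eigenvalues.
Hence $[h,\partial_j]=\lambda_j\partial_j$ with $\lambda_j\in\CC$, and $\lambda_0=1$.
The Jacobi identity
\[
[[h,\partial_j],\theta]=[[h,\theta],\partial_j]+[h,[\partial_j,\theta]]
\]
gives $\lambda_j=\lambda_{j-1}-1$.
So the eigenvalues of $\ad h$ on $\mathfrak g$ are $1,0,\dots,2-e$.
If $e\ge3$, then $\theta$, $h$, and $\delta$ span a copy of $\mathfrak{sl}_2$, and $\mathfrak g$ is a finite-dimensional module over it.
The eigenvalues must then be symmetric about $0$, so $e=3$.

Finally, $hF-\kappa F$ is constant for some $\kappa\in\CC$, and $h\theta^m=\theta^m(h+m)$.
Thus $hQ(\theta)F$ differs from $\kappa Q(\theta)F+\theta Q'(\theta)F$ by a constant.
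It follows that $\theta Q'(\theta)F\in\cL$, so $Q$ divides $XQ'$.
Since $Q(0)\ne0$, this forces $Q=1$.
\end{proof}

Next we find a vector of lowest weight.

\begin{lemma}\label{l:lowest}
If $e=3$, then there is an $r\ge0$ such that $F_{-r}\in\cL$ and $\delta F_{-r}$ is constant.
\end{lemma}

\begin{proof}
Suppose not.
By Lemmas~\ref{l:twist} and~\ref{l:sl2} and induction, every $F_m$ with $m\le0$ lies in $\cL$, and modulo constants
\[
\delta F_m\equiv b_mF_{m-1}\quad\text{with }b_m\ne0,
\qquad
hF_m\equiv(\kappa+m)F_m .
\]
The relation $\delta\theta=\theta\delta+h$ gives $b_{m+1}=b_m+\kappa+m$, so $b_m\sim m^2/2$ as $m\to-\infty$.
For $n\ge1$ we have
\[
\theta\delta^nF=b_0b_{-1}\cdots b_{1-n}\,F_{1-n}.
\]
If $x_0>0$ is small enough, then $|F_{1-n}(x_0)|\ge x_0/2$ for all $n\ge1$.
Hence $|(\theta\delta^nF)(x_0)|\ge c^n(n!)^2$ with some $c>0$.

On the other hand, $F$ lies in a finitely generated algebra $\CC[y_1,\dots,y_s]\subseteq\cL$ that is stable under $\theta$ and $\delta$.
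To see this, take the field generated by $F$, a transcendence basis of $\cL$, and the images of this basis under $\theta$ and $\delta$.
This field is stable under both derivations.
It then suffices to invert a common denominator of the images of its generators.
By induction, $\theta\delta^nF$ is a polynomial of degree $O(n)$ in the $y_i$, and the absolute values of its coefficients have sum at most $C^nn!$.
Evaluating at a small $x_0>0$ where all $y_i$ converge contradicts the lower bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:t}]
Let $r$ be as in Lemma~\ref{l:lowest} if $e=3$, and let $r=0$ otherwise.
The series $g=(1-\Pi_p)F_{-r}$ lies in $\cL$ and has multiplicative coefficients.
By Lemma~\ref{l:conv},
\[
t=\frac{g(x^q)}{g(x)}=x^{q-1}+\cdots
\]
is meromorphic on the unit disc.
If $e\ge2$, then $hg\in\CC g$.
If $e=3$, then $\delta g=0$.
By \eqref{eq:partial}, both $t$ and $\sigma_qt$ are therefore killed by $\partial_1,\dots,\partial_{e-1}$.
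Moreover, whenever $h$ or $\delta$ is defined,
\[
h\theta^it=i\,\theta^it,\qquad
\delta\theta t=0,\qquad
\delta\theta^2t=\theta t,\qquad
\delta\theta^3t=3\theta^2t .
\]
So these derivations also kill $\cS(t)$.
The common kernel of $\partial_1,\dots,\partial_{e-1}$ in $M_0$ is a line.
It contains $\dd t\ne0$, as well as $\dd\sigma_qt$ and $\dd\cS(t)$.
Hence $\sigma_qt$ and $\cS(t)$ are algebraic over $\CC(t)$.
\end{proof}

\section{Schwarzian equations with a modular equation}\label{s:schwarz}

This section is independent of the previous two.
Its purpose is the following dichotomy.

\begin{theorem}\label{t:curve}
Let $t$ be a nonconstant meromorphic function on the open unit disc, and let $q\ge2$ be an integer.
If $t(x^q)$ and $\cS(t)$ are algebraic over $\CC(t)$, then $t$ is algebraic over $\CC(x)$ or over $\CC(J)$.
\end{theorem}

The field $\overline{\CC(t)}$ is stable under $\sigma_q^{\pm1}$ and $T_1^{\pm1}$.
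Consequently,
\begin{equation}\label{eq:affine}
t(a\tau+b)\text{ is algebraic over }\CC(t)\qquad\text{for all $a\in q^\Z$ and $b\in\Z[1/q]$.}
\end{equation}

Let $C$ be the compact Riemann surface with function field $\cF=\CC(t,\cS(t))$.
The elements of $\cF$ are meromorphic on the unit disc.
This gives a holomorphic map from the disc to $C$, and hence a map $\varpi\colon\HH\to C$.
Let $C^\circ$ be obtained from $C$ by removing the image of $x=0$, the poles of $t$ and of $\cS(t)$, and the ramification points of $t$.
Let $\HH^\circ=\varpi^{-1}(C^\circ)$.
This set is connected, and it contains all $\tau$ with large imaginary part.
Since $\cS(t)$ has a pole at each zero of $\theta t$ in $\HH$, the map $\varpi$ is locally biholomorphic on $\HH^\circ$.

The local inverses of $\varpi$ have Schwarzian derivative $-\cS(t)$ with respect to $t$.
So they are quotients of solutions of a linear equation of order two without singularities on $C^\circ$.
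They continue along every path in $C^\circ$ as locally injective maps to the Riemann sphere.
We call the resulting germs \defit{branches}.
Since $\HH^\circ$ is connected, all branches are continuations of each other.
The monodromy group $\Gamma\subseteq\PSL_2(\CC)$ permutes the branches at each point simply transitively.
A small loop around $x=0$ has monodromy $\tau\mapsto\tau+1$.

We distinguish two cases, according to whether $\Gamma$ fixes $\infty$.

\subsection{Affine monodromy}

We recall a classical fact about differentials of the third kind.

\begin{lemma}\label{l:periods}
Let $X^\circ$ be the complement of a nonempty finite set in a compact Riemann surface $X$.
For every homomorphism $\xi\colon\pi_1(X^\circ)\to\R$ there is a unique meromorphic differential $\omega_\xi$ on $X$ that is holomorphic on $X^\circ$, has at most simple poles, has purely imaginary residues, and satisfies $\xi=\re\int\omega_\xi$.
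Its formation commutes with pullback by nonconstant holomorphic maps of compact Riemann surfaces.
\end{lemma}

\begin{proof}
Suppose that such a differential has purely imaginary periods.
Then its residues vanish.
So it is holomorphic on $X$, and hence zero.
If $X$ has genus $g$ and $s$ points were removed, then both the differentials and the homomorphisms form real vector spaces of dimension $2g+s-1$.
This proves existence and uniqueness.
The last claim follows from uniqueness.
\end{proof}

\begin{lemma}\label{l:affine}
If $\Gamma$ fixes $\infty$, then $t$ is algebraic over $\CC(x)$.
\end{lemma}

\begin{proof}
Continuation along a loop changes a branch $\phi$ into $\alpha\phi+\beta$.
The multiplier $\alpha$ is a homomorphism $\pi_1(C^\circ)\to\CC^\times$.
If it is trivial, then $\beta$ is a homomorphism $\pi_1(C^\circ)\to\CC$.

Let $C'$ be the compact Riemann surface of the compositum $\cF\cdot\sigma_q\cF$.
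It comes with maps $\varpi'\colon\HH\to C'$ and $\pr_1,\pr_2\colon C'\to C$ such that $\pr_1\varpi'(\tau)=\varpi(\tau)$ and $\pr_2\varpi'(\tau)=\varpi(q\tau)$.
Thus $\phi_2\circ\pr_2=q\,\phi_1\circ\pr_1$ for suitable branches $\phi_1$ and $\phi_2$.
On $\pr_1^{-1}(C^\circ)\cap\pr_2^{-1}(C^\circ)$ we obtain
\begin{equation}\label{eq:pullback}
\pr_2^*\alpha=\pr_1^*\alpha,
\qquad\text{and}\qquad
\pr_2^*\beta=q\pr_1^*\beta\quad\text{if $\alpha$ is trivial.}
\end{equation}

Let $\lambda\colon\CC^\times\to\R$ be any group homomorphism, and let $\omega=\omega_{\lambda\circ\alpha}$.
Write $\varpi^*\omega=w(x)\,dx/x$ with a Laurent series $w$.
By \eqref{eq:pullback} we have $\pr_2^*\omega=\pr_1^*\omega$, so $qw(x^q)=w(x)$.
This forces $w=0$, and hence $\lambda\circ\alpha=0$.
Since $\lambda$ is arbitrary, the values of $\alpha$ are roots of unity, and $\alpha$ has finite image.

The kernel of $\alpha$ defines a finite cover of $C^\circ$.
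The map from a small punctured disc around $x=0$ lifts to this cover.
Everything so far has used $\varpi(\tau)$ only for large $\im\tau$.
So we may replace $\cF$ by the function field of the cover, and assume that $\alpha$ is trivial.

Now let $\lambda\colon\CC\to\R$ be $\Q$-linear with $\lambda(1)=1$, and let $\omega=\omega_{\lambda\circ\beta}$.
This time \eqref{eq:pullback} gives $w(x^q)=w(x)$, so $w$ is constant.
It is purely imaginary, and the loop around $x=0$ shows that $\re(2\pi\ii w)=1$.
Hence $\varpi^*\omega=d\tau$, so $\omega=d\phi$ and $\beta=\int\omega$.
It follows that $\lambda\circ\beta=\re\beta$ for every such $\lambda$.
This is only possible if $\beta$ takes rational values.
Choose $m\ge1$ such that $m\beta$ takes integer values.
Then $\exp(2\pi\ii m\phi)$ is single-valued on $C^\circ$.
It is meromorphic on $C$, since $\omega$ has only simple poles.
Thus $x^m\in\cF$.
\end{proof}

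\subsection{Non-affine monodromy}

\begin{lemma}\label{l:boundary}
If $\Gamma$ does not fix $\infty$, then $t(\tau)$ has no meromorphic continuation from $\HH$ to a neighbourhood of a real point.
\end{lemma}

\begin{proof}
Suppose that it continues to a disc around a real point $\tau_0$.
We may assume that $\tau_0\in\Z[1/q]$.
For $m\ge0$, let
\[
t_m(\tau)=t\big(\tau_0+q^{-m}(\tau-\tau_0)\big).
\]
On any given disc around $\tau_0$, this function is meromorphic once $m$ is large.
By \eqref{eq:affine} there is an irreducible polynomial $\Phi_m$ with $\Phi_m(t,t_m)=0$ on $\HH$.

Choose $\gamma\in\Gamma$ with $\gamma\infty\ne\infty$.
Choose a half-plane $\HH_Y=\{\im\tau>Y\}\subseteq\HH^\circ$ for which $\gamma\HH_Y$ is bounded.
Let $\tau_1\in\HH_Y$, and let $\phi$ be the local inverse of $\varpi$ with value $\tau_1$.
There is a loop along which $\phi$ continues to $\gamma\circ\phi$.
After a small perturbation of the loop, the continuation avoids $\infty$ and hence stays bounded.
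Take $m$ so large that $t_m$ is meromorphic on a disc around $\tau_0$ that contains these values and the closure of $\gamma\HH_Y$.

Continuing the identity $\Phi_m(t,t_m\circ\phi)=0$ along the loop gives $\Phi_m(t(\tau),t_m(\gamma\tau))=0$ near $\tau_1$, and hence on $\HH_Y$.
Since $t$ has period $1$, the function $t_m$ takes only finitely many values at the points $\gamma(\tau_1+n)$ with $n\in\N$.
These points converge to $\gamma\infty$.
So $t_m$ is constant, a contradiction.
\end{proof}

We use the following form of Margulis's theorem \cite[Chapter IX]{Mar91}.
A non-cocompact lattice in $\PSL_2(\R)$ that has infinite index in its commensurator is arithmetic, and hence commensurable with a conjugate of $\PSL_2(\Z)$.

\begin{proof}[Proof of Theorem~\ref{t:curve}]
By Lemma~\ref{l:affine} we may assume that $\Gamma$ does not fix $\infty$.

We claim that every branch is a local inverse of $\varpi$.
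Continue a local inverse along a path in $C^\circ$, and suppose that the property is lost.
It is an open condition, so there is a first germ at which it fails.
The value $\tau^*$ of this germ lies in $\HH\cup\R\cup\{\infty\}$.
Its inverse is holomorphic on a small round disc $V$ around $\tau^*$ in the Riemann sphere.
This inverse agrees with $\varpi$ on a nonempty open subset of the connected set $V\cap\HH$, and hence on all of it.
By Lemma~\ref{l:boundary}, the disc $V$ contains no real point.
So $\tau^*\in\HH$, and the germ is a local inverse after all.

It follows that $\Gamma$ preserves $\HH^\circ$, that $\varpi\circ\gamma=\varpi$ for $\gamma\in\Gamma$, and that $\varpi$ induces a bijection $\Gamma\backslash\HH^\circ\to C^\circ$.
So $\Gamma$ is a discrete subgroup of $\PSL_2(\R)$.
The induced map $\Gamma\backslash\HH\to C$ is injective with cofinite image, and there are no elliptic points over $C^\circ$.
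Hence $\Gamma$ has finite covolume, and $C$ is the compactification of $\Gamma\backslash\HH$ by its cusps.

Let $\beta(\tau)=a\tau+b$ be as in \eqref{eq:affine}.
The functions $t\circ\beta$ and $\cS(t)\circ\beta$ are meromorphic on $\HH$ and algebraic over $\cF$, so they have finite $\Gamma$-orbits.
Thus $\varpi\circ\beta$ is invariant under a subgroup $\Gamma_1$ of finite index in $\Gamma$, and $\beta\Gamma_1\beta^{-1}\subseteq\Gamma$.
So $\beta$ commensurates $\Gamma$.
In particular, the commensurator is not discrete.

By Margulis's theorem, $\Gamma$ is commensurable with $g\PSL_2(\Z)g^{-1}$ for some $g\in\PSL_2(\R)$.
Since $\infty$ is a cusp of $\Gamma$, we can take $g(\tau)=a_0\tau+b_0$.
The commensurator $g\PGL_2^+(\Q)g^{-1}$ contains $\tau\mapsto\tau+1$ and $\tau\mapsto q\tau$.
This gives $1/a_0\in\Q$ and $(q-1)b_0/a_0\in\Q$.
Therefore $\Gamma$ is commensurable with $\PSL_2(\Z)$, and $t$ is algebraic over $\CC(J)$.
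\end{proof}

\section{Multiplicative forms on subgroups of finite index}\label{s:cong}

The previous sections will produce a form of rational weight on some subgroup of finite index in $\SL_2(\Z)$, possibly with poles at the cusps.
We now show that multiplicativity forces such a form to be classical.

\begin{proposition}\label{p:congruence}
Let $G$ be a power series with multiplicative coefficients that converges on the open unit disc.
Suppose that
\[
H=G+c_0+c_1E_2=\varphi\,\Delta^{k/12},
\]
where $k\in\Q$, the function $\varphi\ne0$ is algebraic over $\CC(J)$, and $c_0,c_1\in\CC$ with $c_1=0$ unless $k=2$.
Then $k\in\frac12\Z$, and $H$ is a holomorphic modular form of weight $k$ on a congruence subgroup.
\end{proposition}

Since $\Delta$ has no zeros, the function $\varphi$ is holomorphic on $\HH$.
Being algebraic over $\CC(J)$, it is invariant under a subgroup of finite index in $\SL_2(\Z)$ and meromorphic at the cusps.

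\subsection{Poles at the cusps}

\begin{lemma}\label{l:cusps}
The form $H$ is holomorphic at every cusp.
\end{lemma}

\begin{proof}
There is no pole at $\infty$.
For $s=a/c\in\Q$ in lowest terms, let $m(s)\ge0$ be the order of the pole of $H$ at $s$, measured in the variable $x$ after moving $s$ to $\infty$ by an element of $\SL_2(\Z)$.
The function $m$ takes only finitely many values.
Since $E_2(s+\ii y)$ is bounded by a power of $1/y$ for small $y$,
\[
\mu(s):=\lim_{y\to0^+}y\log^+|G(s+\ii y)|=\frac{2\pi m(s)}{c^2}.
\]
Suppose that $\mu$ is not identically zero.
Then it has a maximum $\mu_0>0$, which is attained at only finitely many points modulo $\Z$.
Let $s$ be one of them.
If the prime $\ell$ is large, then $\mu(s+j/\ell^2)<\mu_0$ for $0<j<\ell^2$.
Evaluate \eqref{eq:solve} at $\tau=s+\ii y$.
The terms of the first kind have growth rate less than $\mu_0$, and those of the second kind have growth rate at most $\mu_0/\ell$.
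This contradicts $\mu(s)=\mu_0$.
\end{proof}

\subsection{The congruence kernel}

Let $\widetilde\SL_2(\R)$ be the universal cover of $\SL_2(\R)$, and let $Z\cong\Z$ be the kernel of the covering map.
For a subring $R\subseteq\Q$, let $S(R)$ be the preimage of $\SL_2(R)$.
We write $\Ad$ and $\Ad_f$ for the adeles and the finite adeles of $\Q$.

We need two theorems of Moore \cite{Moo68}.
First, the universal topological central extension of $\SL_2(\Q_\ell)$ has as its kernel the group of roots of unity in $\Q_\ell$.
For odd $\ell$, this group is cyclic of order $\ell-1$.
Second, a topological central extension of $\SL_2(\Ad)$ by a finite cyclic group $\mu$ that splits over $\SL_2(\Q)$ is induced from the metaplectic double cover by a homomorphism $\{\pm1\}\to\mu$.
If it is nontrivial, then it splits over no local factor.

The following consequence is a case of a theorem of Deligne \cite{Del78}, whose argument we recall.

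\begin{lemma}\label{l:deligne}
For every prime $\ell$, the profinite completion of $S(\Z[1/\ell])$ is $\prod_{p\ne\ell}\SL_2(\Z_p)$.
\end{lemma}

\begin{proof}
Let $S'$ be the completion of $S(\Q)$ with respect to the subgroups of finite index in $S(\Z[1/\ell])$.
By Serre \cite{Ser70}, every subgroup of finite index in $\SL_2(\Z[1/\ell])$ is a congruence subgroup.
So $S'$ is a central extension of the restricted product $\prod'_{p\ne\ell}\SL_2(\Q_p)$ by the closure $\overline Z$ of the image of $Z$.

Suppose that $\overline Z$ has a finite quotient $\mu\ne1$.
Divide $\widetilde\SL_2(\R)\times\SL_2(\Q_\ell)\times S'$ by the kernel of the map $Z\times\overline Z\to\mu$ given by $(\zeta,\zeta')\mapsto\zeta/\zeta'$.
The result is a central extension of $\SL_2(\Ad)$ by $\mu$.
It splits over $\SL_2(\Q)$ and over $\SL_2(\Q_\ell)$, but not over $\SL_2(\R)$.
This contradicts Moore's theorem.
\end{proof}

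Let $\widehat S$ be the completion of $S(\Q)$ with respect to the subgroups of finite index in $S(\Z)$.
There is an exact sequence
\[
1\longrightarrow\cC\longrightarrow\widehat S\longrightarrow\SL_2(\Ad_f)\longrightarrow1
\]
with $\cC$ profinite.
Through conjugation, the groups $\SL_2(\Ad_f)$ and $\PGL_2^+(\Q)$ act on the set of isomorphism classes of continuous irreducible complex representations of $\cC$.
We write these actions as $\rho\mapsto\rho^g$.

Let $\cA_0$ be the field of modular functions for all subgroups of finite index in $\SL_2(\Z)$, and let $\cA_k=\cA_0\,\Delta^{k/12}$.
The slash action of weight $k$ of $S(\Q)$ preserves $\cA_k$, and each element is fixed by a subgroup of finite index in $S(\Z)$.
So the action extends to $\widehat S$, and $\cA_k$ is the direct sum of its $\cC$-isotypic components.
We say that $\rho$ \defit{occurs} in an element if its $\rho$-component is nonzero.
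Composition with an affine map $\beta\in\PGL_2^+(\Q)$ carries the $\rho$-component to the $\rho^\beta$-component.

A generator of $Z$ lies in $\cC$ and acts on $\cA_k$ as $\exp(\pm2\pi\ii k)$.
The elements of $\cA_0$ fixed by $\cC$ are the modular functions for congruence subgroups.
Congruence forms of integral weight are also fixed by $\cC$.
In particular, $\cC$ acts on $\vartheta\in\cA_{1/2}$ by a character $\varepsilon$ of order $2$, which is nontrivial on $Z$.
This character is fixed by $\SL_2(\Ad_f)$, because every translate of $\vartheta$ under $S(\Q)$ is $\vartheta$ times a modular function for a congruence subgroup.

\begin{lemma}\label{l:ihara}
Let $\rho$ be a continuous irreducible representation of $\cC$, and let $n$ be the order of its image.
Suppose that the class of $\rho$ is fixed by $\SL_2(\Q_\ell)$ for a prime $\ell\equiv-1\bmod4n$.
Then $\rho$ is trivial or equal to $\varepsilon$.
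\end{lemma}

\begin{proof}
First note that the stabilizer in $\SL_2(\Ad_f)$ of any class $\rho$ is open.
Indeed, the profinite completion of $S(\Z)$ has an open normal subgroup $V$ with $V\cap\cC\subseteq\ker\rho$, and then $[V,\cC]\subseteq\ker\rho$.

Let $\widehat S_\ell\subseteq\widehat S$ be the preimage of $\SL_2(\Q_\ell)\times\prod_{p\ne\ell}\SL_2(\Z_p)$.
By the hypothesis and the previous paragraph, $\rho$ has a finite orbit under $\widehat S_\ell$.
Let $\cC'$ be the intersection of $\ker\varepsilon$ with the kernels of the members of this orbit.
Then $\cC'$ is normal in $\widehat S_\ell$, and $A=\cC/\cC'$ is a finite group of exponent dividing $2n$.
Put $\cE=\widehat S_\ell/\cC'$.

Inside the preimage of $\SL_2(\Q_\ell)$ in $\cE$, the centralizer of $A$ has finite index.
It therefore maps onto $\SL_2(\Q_\ell)$ and is a central extension of this group.
Let $\cE'$ be the closure of its commutator subgroup.
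Then $\cE'$ is normal in $\cE$, and it is a topologically perfect central extension of $\SL_2(\Q_\ell)$.
By Moore's theorem, $A\cap\cE'$ is cyclic of order dividing $\ell-1$.

The group $\cE/\cE'$ is an extension of $\prod_{p\ne\ell}\SL_2(\Z_p)$ by $A/(A\cap\cE')$.
It is profinite, and $S(\Z[1/\ell])$ has dense image in it.
Lemma~\ref{l:deligne} now shows that $A\subseteq\cE'$.
So $A$ is cyclic of order dividing $\gcd(\ell-1,2n)=2$.
Hence $\ker\varepsilon=\cC'\subseteq\ker\rho$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:congruence}]
By the remark after \eqref{eq:solve}, constants satisfy that relation.
The series $E_2$ satisfies it up to a linear combination of differences $E_2(\tau+b)-E_2(\tau)$ and $E_2(\ell\tau+b)-E_2(\ell\tau)$ with $b\in\Q$.
These differences are congruence forms of weight $2$.
Hence, for every prime $\ell$,
\begin{equation}\label{eq:mod-cong}
H-\sum_{\beta\in\cB_\ell}c_\beta\,H\circ\beta\quad\text{is fixed by }\cC .
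\end{equation}

Let $\rho$ be a nontrivial representation that occurs in $H$, and let $n$ be the order of its image.
Its stabilizer $\Sigma\subseteq\SL_2(\Ad_f)$ is open, so it contains $\SL_2(\Z_\ell)$ for all large $\ell$.
By \eqref{eq:mod-cong}, for every $\ell$ there are $\beta_\ell\in\cB_\ell$ and a representation $\rho_\ell$ occurring in $H$ such that $\rho=\rho_\ell^{\beta_\ell}$.
Only finitely many representations occur in $H$.
So there are distinct large primes $\ell,\ell'\equiv-1\bmod4n$ with $\rho_\ell=\rho_{\ell'}$.
Then $\beta=\beta_{\ell'}^{-1}\beta_\ell$ fixes $\rho$, and hence normalizes $\Sigma$.

The matrix of $\beta_{\ell'}$ lies in $\GL_2(\Z_\ell)$, while that of $\beta_\ell$ does not lie in $\Q_\ell^\times\GL_2(\Z_\ell)$.
So $\beta$ does not normalize $\SL_2(\Z_\ell)$.
Since $\SL_2(\Z_\ell)$ is a maximal subgroup of $\SL_2(\Q_\ell)$, it follows that $\SL_2(\Q_\ell)\subseteq\Sigma$.
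Lemma~\ref{l:ihara} gives $\rho=\varepsilon$.

Thus only the trivial character and $\varepsilon$ can occur in $H$.
The action of $Z$ shows that $2k\in\Z$ and that $\cC$ acts on $H$ by $\varepsilon^{2k}$.
So $H/\vartheta^{2k}$ is a modular function for a congruence subgroup.
Together with Lemma~\ref{l:cusps}, this proves the proposition.
\end{proof}

\section{Completing the proof}\label{s:end}

It remains to combine the preceding results and to derive the corollaries.
We use the classical formulas
\begin{equation}\label{eq:classical}
\Delta=\frac{(\theta J)^6}{J^4(J-1728)^3},\qquad E_2=\frac{\theta\Delta}{\Delta},\qquad\cS(J)\in\CC(J),
\end{equation}
and Mahler's theorem \cite{Mah69} that $\df J$ has transcendence degree $3$.

\begin{proof}[Proof of Theorem~\ref{t:main}]
The fields $\CC(x)$ and $\df J$ are rigid by Lemma~\ref{l:schwarz-rigid}.
A series as in \ref{main:rat} lies in the first field.
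A series as in \ref{main:mod} is algebraic over the second, by \eqref{eq:classical}.
In both cases it is rigid by Lemma~\ref{l:rigid}.

Conversely, let $F$ be rigid.
We may assume that $F$ is not a polynomial, so that Sections~\ref{s:deform} and~\ref{s:lie} apply.
Let $t$ be as in Proposition~\ref{p:t}.
Then $\cL=\overline{\df t}$ by Lemma~\ref{l:unipotent}, and Theorem~\ref{t:curve} leaves two cases.

\smallskip
\emph{Case 1: $t$ is algebraic over $\CC(x)$.}
Then $\cL=\overline{\CC(x)}$.
The series $Q(\theta)F$ is algebraic, so $F$ is $D$-finite.
By Theorem~\ref{t:bbc}, some $\theta^mF$ is rational, and hence $Q$ divides $X^m$.
Since $Q(0)\ne0$, we get $Q=1$.
So $F$ is algebraic, and it is rational by Theorem~\ref{t:bbc}.

\smallskip
\emph{Case 2: $t$ is algebraic over $\CC(J)$.}
Then $\cL=\overline{\df J}$, so $e=3$, and $hJ=\delta J=0$.
From \eqref{eq:partial} and \eqref{eq:classical} we obtain
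\[
h\Delta=6\Delta,\qquad\delta\Delta=0,\qquad hE_2=E_2,\qquad\delta E_2=6 .
\]
Let $G=F_{-r}$ be as in Lemma~\ref{l:lowest}.
It converges on the unit disc by Lemma~\ref{l:conv}.
There are constants $\kappa$, $b$, and $b'$ with $hG=\kappa G+b$ and $\delta G=b'$.
The relation $[h,\delta]=-\delta$ gives $\kappa b'=b'$.
So $b'=0$ unless $\kappa=1$, and the series $G_1=G-\frac{b'}{6}E_2$ satisfies
\[
\delta G_1=0\qquad\text{and}\qquad hG_1=\kappa G_1+b .
\]

The differentials $\dd J$ and $\dd\Delta$ are linearly independent, so they span the kernel of $\delta$ in $M_0$.
Hence $G_1$ is algebraic over $\CC(J,\Delta)$.
Expand it as a Puiseux series $\sum_s\varphi_s\Delta^s$ in the variable $\Delta$, with coefficients in $\overline{\CC(J)}$.
Here $h$ acts as $6\Delta\,\partial/\partial\Delta$.
Therefore $(6s-\kappa)\varphi_s=0$ for $s\ne0$, and $\kappa\varphi_0=-b$.
It follows that $G_1$ differs by a constant from $\varphi\,\Delta^{k/12}$, where $\varphi\in\overline{\CC(J)}$ and $k=2\kappa$, with $k$ rational if $\varphi\ne0$.

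If $\varphi=0$, then $G$ is a linear combination of $1$ and $E_2$.
Otherwise Proposition~\ref{p:congruence} applies.
Since $F=\theta^rG$, statement~\ref{main:mod} holds in both cases.
\end{proof}

For the explicit list we need a standard observation.
Call two multiplicative sequences \defit{equivalent} if they agree on all integers coprime to some $N\ge1$.

\begin{lemma}\label{l:independent}
Suppose that a multiplicative sequence agrees with a linear combination of multiplicative sequences on all integers coprime to some $N\ge1$.
Then it is equivalent to one of them.
\end{lemma}

\begin{proof}
Otherwise, after enlarging $N$, there is a nontrivial relation $\sum c_ia_i(n)=0$, valid for $n$ coprime to $N$, between pairwise inequivalent multiplicative sequences.
Take one with the fewest terms, over all $N$.
It has at least two terms.
Choose a prime power $q$ coprime to $N$ with $a_1(q)\ne a_2(q)$.
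Then $\sum c_i\big(a_i(q)-a_1(q)\big)a_i(n)=0$ for $n$ coprime to $qN$.
This is a shorter nontrivial relation.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:list}]
For rational $F$ the claim follows from Theorem~\ref{t:bbc}, in which $r\ge0$ in this case, and Lemma~\ref{l:independent}.
Let $a$, $H$, and $k$ be as in \ref{main:mod} of Theorem~\ref{t:main}.
Since $H$ has period $1$, it is a form on $\Gamma_1(N)$ for some $N$ divisible by $4$.

Suppose that $k$ is an integer.
On integers coprime to $N$, the sequence $a$ is a linear combination of coefficient sequences of newforms and of Eisenstein series, including $E_2$ \cite[Sections 4.6 and 4.7]{Miy89}.
Now apply Lemma~\ref{l:independent}.

Suppose that $k$ is not an integer.
For a prime $\ell\equiv1\bmod N$, let $T(\ell^2)$ be the Hecke operator.
By Shimura's formula \cite[Theorem 1.7]{Shi73} and multiplicativity, the $n$-th coefficient of
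\[
H_\ell=\ell^{3/2-k}\big(T(\ell^2)H-a(\ell^2)H\big)
\]
is $\big(\frac n\ell\big)a(n)$ for $0<n<\ell$.
Assume that the support of $a$ meets infinitely many square classes.
For any $m$, it then contains $n_1,\dots,n_m$ that lie in distinct square classes of the $N$-th cyclotomic field.
By Chebotarev's theorem, the functions $\ell\mapsto\big(\frac{n_i}\ell\big)$ are linearly independent on the large primes $\ell\equiv1\bmod N$.
So the $H_\ell$ span a space of dimension at least $m$.
This is impossible for large $m$, since they all have weight $k$ and level $N$.

Thus $a$ is supported on finitely many square classes.
By a theorem of Vign\'eras \cite[Th\'eor\`eme 3]{Vig77}, such a form has weight $\frac12$ or $\frac32$ and is a linear combination of unary theta series.
Lemma~\ref{l:independent} shows that, up to finitely many Euler factors, $\sum a(n)n^{-s}=L(2s-j,\chi)$ with $j=k-\frac12$ and $\chi(-1)=(-1)^j$.
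\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:fuchsian}]
Let $t$ be a nonconstant automorphic function for $\Gamma$, meromorphic at the cusps.
Then $\cS(t)$ is also such a function, so $\df t$ is rigid by Lemma~\ref{l:schwarz-rigid}.
A suitable power of $f(0)+F$ is an automorphic function times a power of $\theta t$.
Hence $F$ is algebraic over $\df t$, and it is rigid by Lemma~\ref{l:rigid}.

Suppose that $F$ is rational in $x$, and choose $\gamma\in\Gamma$ with $\gamma\infty\ne\infty$.
Then $F(\gamma\tau)$ is not meromorphic at $\gamma^{-1}\infty$.
But the transformation law shows that a power of $f(0)+F(\gamma\tau)$ is meromorphic there.
This is impossible, since that power is a nonconstant periodic function of $\gamma\tau$.
So \ref{main:mod} of Theorem~\ref{t:main} holds.
\end{proof}

\end{document}
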